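# Nearly sharp bounds on the number of collisions of hard balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ identical elastic balls in a Euclidean space of any dimension undergo at most $\exp(Cn\log^3n)$ collisions, and that $\exp(cn\log n)$ collisions can occur. In every fixed dimension we prove the upper bound $\exp(C_d\,n\log\log n)$, which matches the known exponential examples up to the factor $\log\log n$ in the exponent.

## 1. Introduction

Consider $n$ balls of unit mass and unit diameter that move freely in $\mathbb R^d$ and collide elastically. A *motion* is such an evolution on a compact time interval with finitely many collisions, no two of them simultaneous. Let $\operatorname{MaxCol}(n,d)$ be the supremum of the number of collisions. Estimating it is a problem that goes back to Sinai. Vaserstein [V] proved that every trajectory has finitely many collisions. The best previous bounds are as follows.

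* Burago, Ferleger and Kononenko [BFK] proved $\operatorname{MaxCol}(n,d)\le(32n^{3/2})^{n^2}$ for all $d$. This bound is an ingredient of the Deng–Hani–Ma derivation of the Boltzmann equation; see [BGSS].
* Burdzy [B] proved $\operatorname{MaxCol}(n,d)\le\exp(C5^dn\log n)$. He identified two separate obstacles, one local and one global, to reaching an exponent $o(n\log n)$.
* Burago and Ivanov [BI] proved $\operatorname{MaxCol}(n,3)\ge2^{\lfloor n/2\rfloor}$ and $\operatorname{MaxCol}(n,n-1)\ge2^{n-1}-1$. Qiu [Q] proved $\operatorname{MaxCol}(n,2)\ge2^{\lfloor n/2\rfloor}$.

Serre [S] showed that only $O(n^2)$ collisions change velocities significantly. His estimate leaves open how many weak collisions there can be. We count all collisions.

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for all large $n$,*
$$\exp(cn\log n)\le\operatorname{MaxCol}(n,n-1)\le\sup_d\operatorname{MaxCol}(n,d)\le\exp(Cn\log^3n).$$

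**Theorem 2.** *For every $d$ there is $C_d$ such that, for all large $n$,*
$$\operatorname{MaxCol}(n,d)\le\exp(C_d\,n\log\log n).$$

The orders of the bounds on $\log\operatorname{MaxCol}$ change as follows.

| | Previously | Now |
|---|---|---|
| unrestricted dimension | between $n$ and $n^2\log n$ | between $n\log n$ and $n\log^3n$ |
| fixed $d\ge2$ | between $n$ and $n\log n$ | between $n$ and $n\log\log n$ |

Thus growth of the type $n^{cn}$ occurs in high dimension, but in no fixed dimension. We do not determine the exact order in either row.

Both upper bounds come from a potential on the set of pairs that collide during a time interval. As in [BFK], we pass to subintervals in which some pairs no longer collide. The potential measures how much the missing pairs matter. Section 2 reduces the problem to short motions, and Section 3 collects basic estimates. Sections 4 and 5 prove Theorem 1, and Section 6 proves Theorem 2.

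**Notation.** Positions and velocities are $x(t),v(t)\in(\mathbb R^d)^n$. For a pair $e=\{i,j\}$ with $i<j$, write $y_e=y_i-y_j$, and define the vector $\nu_e(x)$ by $\langle\nu_e(x),y\rangle=x_e\cdot y_e$. Put
$$g_e=\tfrac12(|x_e|^2-1)\ge0,\qquad w_e=g_e'=x_e\cdot v_e .$$
At a collision of $e$, the velocity jumps by $p\,\nu_e(x)$, where $p=w_e(t+)=-w_e(t-)>0$ is the *impulse*. The speed $|v|$ is constant. Unmarked norms are Euclidean, and logarithms are natural.

## 2. Reduction to short motions

Put $\varepsilon=n^{-100}$. A motion on an interval $I_0$ is *short* if $|v|\,|I_0|\le\varepsilon$.

**Proposition 3.** *Fix $d$, an integer $n_0\ge10$, and a nondecreasing sequence $b_n\ge1$. Suppose that every short motion of $n\ge n_0$ balls has at most $b_n^n$ collisions. Then $\operatorname{MaxCol}(n,d)\le(Cb_n)^n$ for $n\ge n_0$, where $C$ depends only on $n_0$.*

*Proof.* Put $X=Cb_n$. By induction, and by [BFK] for fewer than $n_0$ balls, we may assume $\operatorname{MaxCol}(k,d)\le X^k$ for $k<n$. Normalize so that $\sum x_i\equiv0$ and $|v|=1$, and let $\rho=|x|$.

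The function $\rho\rho'=\langle x,v\rangle$ has slope $1$ and upward jumps. Hence $\{\rho\le n^3\}$ is an interval of length at most $2n^3$. It contains at most $4n^{103}b_n^n\le X^n/2$ collisions.

Let $z=x/\rho$. Between collisions,
$$|z'|=\sqrt{1-\rho'^2}/\rho=(\arcsin\rho')',$$
and $\rho'$ jumps upward at collisions. So the curve $z$ has length at most $\pi$.

At a given time, join two balls if their points $z_i$ are within distance $2^{-j}$. Let $G_j$ be a largest component of this graph, and put $s_j=n-|G_j|$. We claim that
$$s_j>j/20\quad\text{for some }0\le j\le j_0:=\lceil\log_2(2n^2)\rceil. \tag{1}$$
Otherwise each $G_j$ contains more than half of the balls, so the $G_j$ are nested. Also $s_j=0$ for $j<20$. A ball of $G_j$ is joined to $G_{j+1}$ by at most $s_{j+1}$ steps of length at most $2^{-j}$. Only $s_{j+1}$ balls lie outside $G_{j+1}$. For $o\in G_{j_0}$ we obtain the contradiction
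$$1=|z|\le\sum_i|z_i-z_o|\le n^22^{-j_0}+\sum_{j\ge19}\Big(\frac{j+1}{20}\Big)^22^{-j}<1 .$$

For each $j\le j_0$, divide $\{\rho>n^3\}$ into at most $2^{j+5}$ intervals, on each of which $z$ has length at most $2^{-j-2}$. Suppose that one of them contains a time with $s=s_j>j/20$. Balls lying in different components at that time stay at distance at least $\rho2^{-j-1}>1$ throughout the interval. The components therefore evolve independently, and the interval contains at most
$$(s+1)X^{n-s}\le X^n(2/X)^{(j+1)/20}$$
collisions. By (1), such intervals cover $\{\rho>n^3\}$. Their total contribution is at most
$$X^n\sum_{j\ge0}2^{j+5}(2/X)^{(j+1)/20}\le X^n/2$$
when $C$ is large. ∎

## 3. Estimates for short motions

In Sections 3, 4 and 6 we fix a short motion on $I_0$ and assume that $n$ is large. In Sections 3 and 4 the threshold does not depend on $d$. An *interval* is a closed subinterval of $I_0$ whose endpoints are not collision times. The functions $v$ and $w$ are evaluated only at non-collision times.

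For an interval $J$, define:

* $N(J)$, the number of collisions in $J$;
* $S(J)$, the set of pairs that collide in $J$;
* $P_e(J)$, the total impulse of $e$ in $J$, and $\mu(J)=\sum_eP_e(J)$;
* $V(J)$, the diameter of $\{v(t):t\in J\}$.

Let $E=S(I_0)$, and let $q$ be the initial configuration. Then $|x(t)-q|\le\varepsilon$, and $1\le|q_e|\le1+2\varepsilon$ for $e\in E$. Write $\nu_e=\nu_e(q)$ and
$$(Ry)_e=\langle\nu_e,y\rangle,\qquad R^TP=\sum_{e\in E}P_e\nu_e,\qquad\mathcal C_S=\{R^TP:P\in\mathbb R_+^S\}\quad(S\subset E).$$
Vectors indexed by $S$ are extended by zero to $E$.

**Lemma 4.** *Let $J=[a,b]$ be an interval.*

*(a) If $P\ge0$, then $\|P\|_1\le\frac12n^3|R^TP|$.*

*(b) We have $|v(b)-v(a)-R^TP(J)|\le2\varepsilon\mu(J)$, $\ V(J)\le2\mu(J)$, and $\mu(J)\le n^3V(J)$.*

*(c) There are $f\in\mathbb R^E$ and $c\in\mathbb R_+^E$ such that*
$$\|w(t)-Rv(t)-f-tc\|_\infty\le4\varepsilon V(J)\qquad(t\in J).$$

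*(d) Let $t\in J$. If $e$ collides in $[a,t]$, then $w_e(t)\ge-2V(J)$. If $e$ collides in $[t,b]$, then $w_e(t)\le2V(J)$.*

*(e) If $J\subset J^*$ and $S(J)=S(J^*)$, then $V(J^*)\le n^4V(J)$ and $\mu(J^*)\le n^8\mu(J)$.*

The last inequality in (b) is a crude local version of Serre's estimate.

*Proof.* (a) Fix $e=\{i,j\}$ with $i<j$. Set $y_k=q_e$ if $q_k\cdot q_e\ge q_i\cdot q_e$, and $y_k=0$ otherwise. Then $Ry\ge0$ and $(Ry)_e=|q_e|^2$. Hence
$$P_e|q_e|^2\le\langle R^TP,y\rangle\le\sqrt n\,|q_e|\,|R^TP|.$$
Sum over $e$.

(b) We have $|\nu_e(x(t))-\nu_e|\le2\varepsilon$, and a velocity jump has norm $\sqrt2p$. This gives the first two inequalities. The third follows from the first and (a).

(c) Write $x(t)=x(a)+(t-a)v(a)+\xi(t)$, so that $|\xi|\le|J|V(J)$. Then
$$w_e(t)=q_e\cdot(v(t)-v(a))_e+w_e(a)+(t-a)|v_e(a)|^2+(x(t)-q)_e\cdot(v(t)-v(a))_e+\xi_e\cdot v_e(a).$$
Each of the last two terms is at most $2\varepsilon V(J)$ in absolute value.

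(d) By (c), $w_e(t)\ge w_e(s)-2V(J)$ for $s<t$ in $J$. Now use that $w_e$ is positive just after a collision of $e$ and negative just before it.

(e) Write $V=V(J)$ and $V^*=V(J^*)$. For $t>b$ in $J^*$, conservation of energy gives
$$|v(t)-v(b)|^2=-2\langle v(b),v(t)-v(b)\rangle=-2\sum p\;x_e(s)\cdot v_e(b),$$
where the sum is over the collisions at times $s\in(b,t)$. Expand $x(s)$ about $b$ as in (c). Since $e\in S(J)$, part (d) gives
$$x_e(s)\cdot v_e(b)\ge w_e(b)-2\varepsilon V^*\ge-2(V+\varepsilon V^*).$$
So $|v(t)-v(b)|^2\le4n^3V^*(V+\varepsilon V^*)$. By time reversal, the same bound holds for $|v(t)-v(a)|^2$ when $t<a$. Thus $V^*\le5\big(n^3V^*(V+\varepsilon V^*)\big)^{1/2}$, which implies $V^*\le n^4V$. The bound on $\mu$ follows from (b). ∎

## 4. The upper bound in arbitrary dimension

### 4.1 The potential

Let $\theta=1/(20\log n)$ and $h(\lambda)=\lambda+\theta(\lambda\log\lambda-\lambda)$, with $h(0)=0$. For $S\subset E$ let
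$$K_S=\{y:\langle\nu_e,y\rangle>0\text{ for all }e\in S\}.$$
This open cone contains $q$. For $y\in K_S$ and $\lambda\in\mathbb R_+^S$, put
$$a_e=\frac{\nu_e}{\langle\nu_e,y\rangle},\qquad M=\mathrm{Id}+\sum_{e\in S}\lambda_ea_ea_e^T,$$
and define
$$\mathcal B_S(y)=\max_{\lambda\in\mathbb R_+^S}\Big(\log\det M-\sum_{e\in S}h(\lambda_e)\Big),\qquad\Phi(S)=\min_{y\in K_S}\big(|y|^2+\mathcal B_S(y)\big).$$
The function $\mathcal B_S$ is an entropy-regularized variant of the weighted volumetric barrier of Lee and Sidford [LS].

The expression being maximized tends to $-\infty$ as $|\lambda|\to\infty$ and has negative definite Hessian in $\lambda$. Moreover $h'(0+)=-\infty$. So the maximizer is unique, has positive entries, and depends smoothly on $y$. We have $\mathcal B_S\ge0$, and $\mathcal B_S\to\infty$ at $\partial K_S$. Hence the minimum is attained. Clearly $\Phi$ is nondecreasing in $S$.

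**Lemma 5.** $0\le\Phi(S)\le8n\log n$.

*Proof.* Let $y$ be a standard Gaussian vector in $(\mathbb R^d)^n$. The points $q_i$ are distinct, so almost surely a unique permutation $\varpi$ maximizes $\sum_iq_i\cdot y_{\varpi(i)}$. By symmetry it is the identity with probability $1/n!$. In that case, comparison with transpositions gives $q_e\cdot y_e>0$ for every pair $e$. Therefore
$$\mathbb P(y\in K_E)\ge1/n!\,. \tag{2}$$

Let $Y$ be $y$ conditioned on $K_E$, with mean $y^0\in K_E$ and covariance $\Sigma$. By (2), its relative entropy with respect to the Gaussian is at most $\log n!$. Gaussians maximize entropy for a given covariance, so
$$|y^0|^2+\Delta\le2\log n!,\qquad\text{where }\Delta=\operatorname{tr}\Sigma-dn-\log\det\Sigma\ge0 .$$

A nonnegative random variable with log-concave density has variance at most its squared mean [BMP]. Apply this to $\langle\nu_e,Y\rangle$. At the point $2y^0$ it gives $a_e^T\Sigma a_e\le\frac14$. Hence, for every $\lambda$,
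$$\log\det M\le\operatorname{tr}(\Sigma M)-dn-\log\det\Sigma\le\Delta+\tfrac14\sum\lambda_e .$$
Since $\max_{t\ge0}(t/4-h(t))=\theta n^{-15}$, we get
$$\Phi(E)\le4|y^0|^2+\Delta+1\le8n\log n.\qquad∎$$

Fix $S$, and let $y,\lambda$ be the optimizers. Put $\tau_e=a_e^TM^{-1}a_e$ and $\sigma_e=\lambda_e\tau_e$. Since $M\succeq\lambda_ea_ea_e^T$, we have $0<\sigma_e\le1$. Stationarity in $\lambda$ and in $y$ gives
$$\tau_e=1+\theta\log\lambda_e,\qquad y=\sum_{e\in S}\sigma_ea_e. \tag{3}$$
If $\lambda_e>1$, then $\tau_e>1$ and $\sigma_e>1$, which is impossible. So $\lambda_e\le1$ and $\tau_e\le1$. Separating the cases $\tau_e\ge\frac12$ and $\tau_e<\frac12$, we find
$$\sigma_e\le\lambda_e\le2\sigma_e+n^{-10}. \tag{4}$$
Write $\sigma(A)=\sum_{e\in A}\sigma_e$.

**Lemma 6.** *Let $A\subset S$.*

*(a) $\Phi(S\setminus A)\le\Phi(S)-\theta\sigma(A)$.*

*(b) Suppose that some nonzero $u\in\mathcal C_S$ satisfies $(Ru)_e\le n^{-6}|u|$ for all $e\in S\setminus A$. Then $\sigma(A)\ge1/12$.*

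*Proof.* (a) Keep $y$ fixed and replace $\lambda$ by any $\lambda'$ that vanishes on $A$. By concavity of $\log\det$ and (3), the expression defining $\mathcal B_S(y)$ decreases by at least
$$\sum_e\big[h(\lambda_e')-h(\lambda_e)-h'(\lambda_e)(\lambda_e'-\lambda_e)\big].$$
Every term is nonnegative. The term for $e\in A$ equals $\theta\lambda_e\ge\theta\sigma_e$.

(b) Normalize $|u|=1$ and write $u=R^TP$ with $P\in\mathbb R_+^S$. Put
$$r_e=\langle a_e,u\rangle,\qquad r=\max_{e\in S}|r_e|,\qquad\beta=\sum_{e\in S}\sigma_e(r_e)_+ .$$
By (3), $\sum\sigma_er_e=\langle y,u\rangle\ge0$. Hence $\langle y,u\rangle\le\beta$ and $\sum\sigma_e|r_e|\le2\beta$. Also
$$1=|u|^2=\sum_eP_e\langle\nu_e,y\rangle r_e\le r\langle y,u\rangle\le r\beta. \tag{5}$$
By Cauchy–Schwarz, $r_e^2\le\tau_e\,u^TMu\le u^TMu$. Using (4) and (5),
$$r^2\le1+\sum\lambda_er_e^2\le1+4r\beta+n^{-8}r^2\le5r\beta+n^{-8}r^2 .$$
Thus $r\le6\beta$.

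Let $Q_e=\sigma_e/\langle\nu_e,y\rangle$. Then $R^TQ=y$, so $\|Q\|_1\le n^3|y|$ by Lemma 4(a). The hypothesis gives
$$\beta\le r\sigma(A)+n^{-6}\|Q\|_1\le r\sigma(A)+n^{-3}|y|.$$
By (5) and Lemma 5, $|y|\le r|y|^2\le rn^2$. Consequently $1\le6(\sigma(A)+1/n)$. ∎

### 4.2 Decreasing the potential

**Lemma 7.** *Let $L=n^{23}$. Every interval $I$ with $N(I)\ge L$ has a subinterval $B$ with*
$$N(B)\ge N(I)/(2L),\qquad\Phi(S(B))\le\Phi(S(I))-\theta/24 .$$

*Proof.* Divide $I$ into $L$ consecutive blocks, each with at least $N(I)/(2L)$ collisions. We claim that there are two blocks $B,B'$ such that the interval $J$ between them satisfies
$$\mu(B),\ \mu(B')\le n^{-10}\mu(J). \tag{6}$$

Suppose not. Order the blocks by total impulse, $0<m_1\le m_2\le\cdots$. Let $H_k$ be the smallest interval containing the first $k$ blocks in this order. Its end blocks have impulse at most $m_k$, so $\mu(H_k)\le(n^{10}+2)m_k$. On the other hand,
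$$\mu(H_{k+n^{20}})\ge n^{20}m_k>n^8\mu(H_k).$$
By Lemma 4(e), $S(H_{k+n^{20}})$ strictly contains $S(H_k)$. This produces a chain of more than $n^2$ strict inclusions between subsets of $E$, which is impossible. The claim follows.

Say that $B$ precedes $B'$. Write $J=[t,t']$ and $S=S(I)$, and let $u=R^TP(J)\in\mathcal C_S$. Then $|u|\ge n^{-3}\mu(J)>0$. For $e\in S(B)\cap S(B')$, Lemma 4(b)–(d) and (6) give
$$(Ru)_e\le w_e(t')-w_e(t)+20\varepsilon\mu(J)\le4\mu(B')+4\mu(B)+20\varepsilon\mu(J)\le n^{-6}|u|.$$
By Lemma 6(b), the union of $S\setminus S(B)$ and $S\setminus S(B')$ has $\sigma$-mass at least $1/12$. So one of these sets has mass at least $1/24$, and Lemma 6(a) applies to it. ∎

By Lemma 5, starting from $I_0$ we can apply Lemma 7 only $O(n\log^2n)$ times in succession. Each application divides the number of collisions by at most $2n^{23}$. Hence $\log N(I_0)=O(n\log^3n)$, with an absolute constant. Proposition 3 now gives the upper bound in Theorem 1. ∎

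## 5. The superexponential lower bound

We use two results of Burago and Ivanov.

**(I)** [BI, Lemma 2.2]. Suppose that the tangent cone of the configuration space at some packing of $n$ balls in $\mathbb R^d$ has a billiard trajectory with $N$ reflections. Then $\operatorname{MaxCol}(n,d)\ge N$.

**(II)** [BI, proof of Lemma 3.5 and (3.10)]. Let $k\ge2$. There are cones with $2k-1$ faces and a billiard trajectory with at least $2^k$ reflections, whose Gram matrix of unit normals is arbitrarily close to the identity. An off-diagonal entry of this matrix vanishes unless both of its indices lie in one of the triples $\{2i-1,2i,2i+1\}$, $1\le i<k$.

We realize such a cone with $k$ of order $n\log n$. Let $a\ge1$ be an integer and $D=8a-1$. Let $\mathcal G$ be the subgraph of the cube $\{0,1\}^D$ induced by the vectors with $4a-1$ or $4a$ ones. It is bipartite and $4a$-regular, and it has $n=\binom{8a}{4a}$ vertices. Two vertices have at most one common neighbour.

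**The packing.** For a vertex $x$, let $\bar x$ be its projection orthogonal to $(1,\dots,1)$. Let $(\mathbf e_x)$ be an orthonormal family in an auxiliary space, and set
$$q_x=(D+1)^{-1/2}\big(\sqrt D\,\bar x,\ \mathbf e_x\big).$$
The squared distance between two of these points is $1$ at Hamming distance one, $2$ at Hamming distance two, and greater than $2$ otherwise. They therefore form a packing with contact graph $\mathcal G$.

The points are affinely independent. Since positive definiteness of a Gram matrix is an open condition, every small perturbation of their squared distances is realized in $\mathbb R^{n-1}$.

Keep the edge lengths equal to $1$. The unit normals of disjoint contacts are orthogonal. Those of contacts $xy$ and $xz$ have inner product $(2-|q_y-q_z|^2)/4$. The pair $\{y,z\}$ determines $x$. So we can prescribe arbitrary small inner products for all pairs of adjacent edges, independently of one another.

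**The pattern.** The graph $\mathcal G$ has a Hamilton cycle, by Mütze's middle levels theorem [M]. Its other edges split into $4a-2$ perfect matchings, by König's theorem. The cycle and $2a-2$ of these matchings form a connected $2a$-regular graph. List its $k=an$ edges along an Euler circuit as $u_1,u_3,\dots,u_{2k-1}$.

Assign the edges of $a$ of the remaining matchings to their endpoints on one side of $\mathcal G$. Assign the edges of the other $a$ matchings to their endpoints on the other side. Each vertex now owns $a$ unused edges, and the circuit passes through it $a$ times. We can therefore choose distinct unused edges $u_{2i}$ such that $u_{2i-1},u_{2i},u_{2i+1}$ share a vertex for each $i<k$.

Prescribe the Gram matrix of (II) on $u_1,\dots,u_{2k-1}$, and make all other pairs of normals orthogonal. The tangent cone is then the product of the cone in (II), an orthant and a linear space. Take the trajectory of (II) in the first factor and a constant interior point in the others. By (I), and since $n\le2^{8a}$,
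$$\operatorname{MaxCol}(n,n-1)\ge2^{an}\ge n^{n/8}.$$
Consecutive values of $\binom{8a}{4a}$ have ratio at most $256$. Adding distant balls at rest gives the lower bound in Theorem 1 for all large $n$. ∎

## 6. Fixed dimension

From now on, constants $C$ and the threshold for $n$ may depend on $d$. Put $\ell=\log n$. By volume comparison, each $q_i$ has boundedly many other centres within distance $2$. Hence $|E|\le Cn$.

### 6.1 Two inequalities

The first is a virial estimate of the kind used by Illner [I].

**Lemma 8.** *For non-collision times $a<t<b$,*
$$V([t,b])^2\le\frac{32}{t-a}\sum_eP_e([a,b])\,g_e(a).$$

*Proof.* Denote the sum by $\Theta$. The vector $z(s)=x(s)-x(a)-(s-a)v(s)$ vanishes near $a$ and is constant between collisions. At a collision of $e$, the quantity $|z|^2$ jumps by
$$2(s-a)\,p\,\big(x_e(s)\cdot x_e(a)-1\big)\le2(s-a)\,p\,g_e(a).$$
Hence $|z(s)|^2\le2(s-a)\Theta$.

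Let $\bar v(s)=(x(s)-x(a))/(s-a)$. Then $|v-\bar v|\le\sqrt{2\Theta/(s-a)}$ and $\bar v'=(v-\bar v)/(s-a)$. So $\bar v$ varies by at most $2\sqrt{2\Theta/(t-a)}$ on $[t,b]$. It follows that $V([t,b])\le4\sqrt{2\Theta/(t-a)}$. ∎

The second uses the dyadic argument of Rademacher and Menshov.

**Lemma 9.** *There is a finite measure $\mathfrak m$ on $(\mathbb R^d)^n$ such that $\int|\varphi|^2\,d\mathfrak m\le Cn\ell^2$ and*
$$\|P\|_\infty^2\le\int\langle\varphi,R^TP\rangle_+^2\,d\mathfrak m(\varphi)\qquad\text{for all }P\in\mathbb R_+^E .$$

*Proof.* Let $\gamma$ be a standard Gaussian vector in $\mathbb R^d$. Rank the balls by decreasing $\gamma\cdot q_i$. For a set $D$ of balls, let $\gamma_D\in(\mathbb R^d)^n$ equal $\gamma$ on $D$ and zero elsewhere. If $D$ is an initial segment of the ranking, then
$$\langle\gamma_D,R^TP\rangle=\sum_{e:\,|e\cap D|=1}P_e|\gamma\cdot q_e| .$$
Every $e$ occurs in this sum for some initial segment.

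Let $\ell_0=1+\lfloor\log_2n\rfloor$. Every initial segment is a disjoint union of at most $\ell_0$ dyadic intervals of ranks. By Cauchy–Schwarz,
$$P_e^2(\gamma\cdot q_e)^2\le\ell_0\sum_{D\text{ dyadic}}\langle\gamma_D,R^TP\rangle^2 .$$
Take expectations and use $|q_e|\ge1$. This proves the required inequality for
$$\mathfrak m=\ell_0\,\mathbb E\sum_{D\text{ dyadic}}(\delta_{\gamma_D}+\delta_{-\gamma_D}).$$
Each ball lies in at most $\ell_0$ dyadic intervals, so $\int|\varphi|^2d\mathfrak m\le2\ell_0^2dn$. ∎

### 6.2 The potential

Let $\Pi_S$ be the nearest-point projection onto the closed convex cone $\mathcal C_S$, and put
$$F(S)=\int|\Pi_S\varphi|^2\,d\mathfrak m .$$
We have $|\varphi-\Pi_S\varphi|^2=|\varphi|^2-|\Pi_S\varphi|^2$. Also $|\varphi-y|^2\ge|\varphi-\Pi_S\varphi|^2+|\Pi_S\varphi-y|^2$ for $y\in\mathcal C_S$. Therefore
$$\int|\Pi_S\varphi-\Pi_{S'}\varphi|^2\,d\mathfrak m\le F(S)-F(S')\qquad(S'\subset S). \tag{7}$$

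Define a seminorm on $\mathbb R^E$ by
$$[z]_S=\sup\big\{\langle Q,z\rangle:\ Q\in\mathbb R^S,\ |R^TQ|^2+n^{-20}|Q|^2\le1\big\}.$$
It is nondecreasing in $S$, and
$$[Ry]_S\le|y|,\qquad[z]_S\le n^{11}\max_{e\in S}|z_e|. \tag{8}$$
Write $[z]_S^2=z^T\Gamma_Sz$, where $0\preceq\Gamma_S\preceq n^{20}\,\mathrm{Id}$.

Let $Z\subset E$ contain each pair independently with probability $\ell^{-2}$. Let $\Gamma_S^Z$ be the principal submatrix of $\Gamma_S$ indexed by $Z$, and put
$$H(S)=\mathbb E\log\det(\mathrm{Id}+\Gamma_S^Z).$$
Then $H$ is nondecreasing and $0\le H\le Cn/\ell$. This use of a random set is modelled on the argument of Katz and Trevisan for locally decodable codes [KT].

Finally, put $\kappa=\ell^{30}$ and
$$\Psi(S)=10|S|\log\kappa+\ell^{-2}F(S)+\ell H(S).$$
All three terms are nondecreasing in $S$, and $0\le\Psi\le Cn\log\ell$.

Among intervals with at least one collision, choose $I$ maximizing $\log N(I)-\Psi(S(I))$. We shall prove that
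$$N(I)<8L^2,\qquad\text{where now }L=n^{100}. \tag{9}$$
This implies $\log N(I_0)\le\Psi(E)+\log(8L^2)\le Cn\log\log n$. Theorem 2 then follows from Proposition 3.

### 6.3 Proof of (9)

Suppose that $N(I)\ge8L^2$, and write $S=S(I)$.

**Step 1: blocks.** Divide $I$ into $L$ consecutive intervals, each with at least $N(I)/(2L)$ collisions. Inside the $k$-th, choose an interval $B_k$ maximizing $N(B)4^{-|S(B)|}$, and put $S_k=S(B_k)$. The two maximality properties give
$$\Psi(S)-\Psi(S_k)\le\log\frac{N(I)}{N(B_k)}\le\log(2L)+|S\setminus S_k|\log4\le\log(2L)+\tfrac12\big(\Psi(S)-\Psi(S_k)\big).$$
All these expressions are therefore at most $2\log(2L)\le201\ell$. In particular $N(B_k)\ge2$, and
$$|S\setminus S_k|\le s:=\frac{\log(2L)}{5\log\kappa}\le\ell,\qquad F(S)-F(S_k)\le201\ell^3,\qquad H(S)-H(S_k)\le201. \tag{10}$$

Split $B_k$ at a non-collision time $t_k$ so that each part has at least a third of its collisions. By the choice of $B_k$, every pair in $S_k$ collides in both parts. Lemma 4(d) gives
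$$|w_e(t_k)|\le2V(B_k)\qquad(e\in S_k). \tag{11}$$

**Step 2: a well-distributed family.** The following selection is the usual way of finding a spread family; compare [ALWZ]. For nonempty $\Omega\subset\{1,\dots,L\}$, let $U(\Omega)=\bigcup_{k\in\Omega}S_k$. Let $J(\Omega)$ be the smallest interval containing all $B_k$ with $k\in\Omega$. Choose $\Omega$ maximizing
$$|\Omega|\,\kappa^{-|U(\Omega)|-|S(J(\Omega))|}.$$
Comparison with the full index set, using (10), gives $|\Omega|\ge L\kappa^{-2s}\ge n^{50}$. Write
$$U=U(\Omega),\qquad J^*=J(\Omega),\qquad T=S(J^*),\qquad V^*=V(J^*)>0,\qquad A_k=U\setminus S_k .$$
For $k\in\Omega$ we have $S_k\subset U\subset T\subset S$ and $|A_k|\le\ell$. Maximality gives
$$\#\{k\in\Omega:A\subset A_k\}\le\kappa^{-|A|}|\Omega|\qquad(A\subset E), \tag{12}$$
$$S(J(\Omega'))=T\qquad\text{if }\Omega'\subset\Omega\text{ and }|\Omega'|>|\Omega|/\kappa. \tag{13}$$

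By Lemma 4(b), $\sum_{k\in\Omega}V(B_k)\le2n^3V^*$. Discard the indices with $V(B_k)>n^{-40}V^*$; there are at most $2n^{43}$ of them. By (11), the remaining indices satisfy
$$|w_e(t_k)|\le2n^{-40}V^*\qquad(e\in S_k). \tag{14}$$
Put $r=3\lceil20\ell\rceil$. Divide the remaining indices into $4r+2$ consecutive *groups* of nearly equal size. Each group $G$ has at least $|\Omega|/\ell^2$ elements, so $S(J(G))=T$ by (13).

Each group also satisfies
$$\mathbb P(A_k\subset Z\text{ for some }k\in G)\ge3/4. \tag{15}$$
To see this, let $X=|G|^{-1}\sum_{k\in G}\ell^{2|A_k|}\mathbf 1_{A_k\subset Z}$, which has mean $1$. By (12), the proportion of $k\in G$ with $A\subset A_k$ is at most $\ell^{-28|A|}$. Hence
$$\mathbb EX^2=|G|^{-2}\sum_{k,k'\in G}\ell^{2|A_k\cap A_{k'}|}\le\max_k\sum_{A\subset A_k}\ell^{-26|A|}\le(1+\ell^{-26})^\ell\le\tfrac54 .$$
Chebyshev's inequality gives (15).

**Step 3: a time with small gaps.** We claim that every group $G$ contains an index $k(G)$ with
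$$\sum_{e\in T}g_e(t_{k(G)})\le3\ell^{-19}\,V(J(G))\,|J(G)|. \tag{16}$$
Divide $G$ into $m=\lfloor\ell^{20}\rfloor$ consecutive parts of nearly equal size. Property (13) applies to each part. Choose a part $G'$, neither first nor last, with $|J(G')|\le|J(G)|/(m-2)$. Since $|G'|\ge n^{40}$, there is $k\in G'$ with $|B_k|\le n^{-40}|J(G)|$.

Every $e\in T$ collides in $J(G)$ both before and after $J(G')$. By Lemma 4(d), $|g_e'|\le2V(J(G))$ on $J(G')$. If $e\in S_k$, then $g_e$ has a zero in $B_k$. There are at most $\ell$ other pairs in $T$, and for each of them $g_e$ has a zero in $J(G')$. Therefore
$$\sum_{e\in T}g_e(t_k)\le2V(J(G))\,|J(G)|\,\Big(n^{-38}+\frac{\ell}{m-2}\Big),$$
which proves (16).

The properties established so far are invariant under time reversal. Reversing time if necessary, we may assume that for at least $2r+1$ groups the time $t_{k(G)}$ lies in the left half of $J(G)$. List $2r+1$ such groups in order as $G_{-r},\dots,G_r$. Put
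$$J_j=J(G_{-j}\cup\dots\cup G_j),\qquad V_j=V(J_j).$$
For the next steps, fix $0\le j\le r-3$, and put
$$W=V_{j+3}+n^{-20}V^*,\qquad k=k(G_{-j-1}).$$
Choose any $k'\in G_{j+1}$.

**Step 4: the normal velocities.** We show that
$$[w(t_k)]_U,\ [w(t_{k'})]_U\le C\sqrt\ell\,W. \tag{17}$$
The proof is the same for both indices, so consider $k$. The random variable
$$\log\frac{\det(\mathrm{Id}+\Gamma_U^Z)}{\det(\mathrm{Id}+\Gamma_{S_k}^Z)}$$
is nonnegative and has mean at most $201$, by (10). By Markov's inequality and (15), we can fix $Z$ for which this variable is at most $804$ and
$$A_i\cup A_{i'}\subset Z\quad\text{for some }i\in G_{-j-2},\ i'\in G_{j+2}.$$
If $M_1\succeq M_2\succ0$, then $M_1\preceq(\det M_1/\det M_2)M_2$. Hence every $z$ supported on $Z$ satisfies
$$[z]_U^2\le e^{804}\big(|z|^2+[z]_{S_k}^2\big). \tag{18}$$

Write $t_k=\alpha t_i+(1-\alpha)t_{i'}$ with $0<\alpha<1$, and take
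$$z=\alpha\mathbf 1_{A_i}w(t_i)+(1-\alpha)\mathbf 1_{A_{i'}}w(t_{i'}).$$
Every pair in $T$ collides in $J_{j+3}$ both before $t_i$ and after $t_{i'}$. Lemma 4(d) therefore gives $|z|\le2\sqrt\ell\,W$.

By Lemma 4(c) on $J_{j+3}$,
$$w(t_k)-\alpha w(t_i)-(1-\alpha)w(t_{i'})=Ry+\zeta,\qquad|y|\le W,\quad\|\zeta\|_\infty\le8\varepsilon W .$$
Together with (8), and with (14) for $i$ and $i'$, this gives $[w(t_k)-z]_U\le2W$. By (8) and (14), we also have $[w(t_k)]_{S_k}\le W$. Hence $[z]_{S_k}\le3W$. Now (18) gives $[z]_U\le C\sqrt\ell\,W$, and (17) follows.

**Step 5: the impulses.** Let $P=P([t_k,t_{k'}])$. We show that
$$\|P\|_\infty\le C\ell^2W. \tag{19}$$
Put $u=v(t_{k'})-v(t_k)$. Then $|u|\le W$ and $|u-R^TP|\le2\varepsilon n^3W$. Fix $\varphi$, and write
$$y=\Pi_S\varphi,\qquad y_U=\Pi_U\varphi=R^TQ,\qquad y_k=\Pi_{S_k}\varphi=R^TQ^k,$$
with $Q\in\mathbb R_+^U$ and $Q^k\in\mathbb R_+^{S_k}$. By Lemma 4(a), both $\|Q\|_1$ and $\|Q^k\|_1$ are at most $n^3|\varphi|$. Define $y_{k'}$ in the same way.

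Since $R^TP\in\mathcal C_S$, we have $\langle\varphi-y,R^TP\rangle\le0$. By Lemma 4(c), every coordinate of $Ru-w(t_{k'})+w(t_k)$ is at most $8\varepsilon W$. Using $Q\ge0$, we obtain
$$\langle\varphi,R^TP\rangle\le W|y-y_U|+\langle Q,w(t_{k'})-w(t_k)\rangle+10\varepsilon n^3W|\varphi| .$$
The vector $Q-Q^k$ is supported on $U$. The definition of the seminorm and (14) give
$$|\langle Q,w(t_k)\rangle|\le[w(t_k)]_U\big(|y_U-y_k|+2n^{-7}|\varphi|\big)+2n^{-37}V^*|\varphi| .$$
The same holds for $k'$. By (17),
$$\langle\varphi,R^TP\rangle_+\le C\sqrt\ell\,W\big(|y-y_U|+|y_U-y_k|+|y_U-y_{k'}|+n^{-6}|\varphi|\big).$$
Square and integrate against $\mathfrak m$. By (7) and (10), the squared bracket has integral at most $C\ell^3$. Lemma 9 now gives (19).

**Step 6: the contradiction.** Apply Lemma 8 with $a=t_k$, $b=t_{k'}$, and $t$ the left endpoint of $J_j$. By the choice of the groups, $t-a\ge\frac12|J(G_{-j-1})|$. The vector $P$ is supported on $T$, so (16) and (19) give
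$$V_j^2\le C\ell^{-17}W^2 .$$
For large $n$ it follows that
$$V_j\le\tfrac12\big(V_{j+3}+n^{-20}V^*\big)\qquad(0\le j\le r-3).$$
Iterating, we get $V_0\le(2^{-r/3}+n^{-20})V^*\le n^{-10}V^*$.

But $S(J_0)=T=S(J^*)$, so Lemma 4(e) gives $V^*\le n^4V_0$. Since $V^*>0$, this is a contradiction. This proves (9), and with it Theorem 2. ∎
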